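# Large perturbations of planar Couette flow become linear at time R log R

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equations near Couette flow in the plane, for an arbitrary integrable vorticity perturbation with Reynolds number $R$. We prove that every such solution converges to a multiple of the fundamental solution of the linearized equation. Enhanced dissipation and linear dynamics set in by time $CR\log R$, with universal constants, and this time scale is optimal. For localized data we obtain weighted convergence rates and identify a nonlinear term of size $t^{-1}\log t$ in the long-time expansion. The main tool is an interaction Morawetz estimate.

## 1. Introduction

Write $z=(x,y)$. The vorticity of a perturbation of the flow $(y,0)$ on $\mathbb R^2$ solves
$$
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\Delta\omega,\qquad u=K*\omega,\qquad K(z)=\frac{(-y,x)}{2\pi|z|^2}. \tag{1.1}
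$$
We have set the viscosity $\nu$ equal to $1$. The general case follows by measuring lengths in units of $\sqrt\nu$, which replaces $\|\omega_0\|_1$ by $\|\omega_0\|_1/\nu$. Throughout,
$$
\|\omega_0\|_1\le A,\qquad R=2+A,\qquad M=\int\omega_0 .
$$
The constants $C,c>0$ are universal unless a dependence is indicated. Let $S(t)$ be the semigroup generated by $\Delta-y\partial_x$, and let $G_t=S(t)\delta_0$. For $t\ge1$ put
$$
|z|_t=|(t^{-3/2}x,\;t^{-1/2}y)|,\qquad w_t=1+|z|_t .
$$

### Previous results

Without the shear, Gallay and Wayne [GW] proved that every solution with integrable vorticity converges to an Oseen vortex. For (1.1), stability for small data is proved in [LLZ].

The best large-data results I know are due to Liu, Zhang and Zhao [LZZ]. For $\omega_0\in L^1$ they construct a unique global mild solution in $C([0,\infty);L^1)\cap C((0,\infty);L^\infty)$, and they prove the heat-equation bound $\|\omega(t)\|_\infty\le CA/t$. Their main theorem [LZZ, Theorem 1.3] reads as follows in our notation. If $m\ge3$, $m_0>7m/2$ and $B=\|(1+|z|)^{m_0}\omega(1)\|_2<\infty$, then
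$$
t\,\|w_t^m(\omega(t)-MG_t)\|_2\le C_{m,m_0}\,t^{-1/2}(1+B)^{a}B\qquad\text{for } t\ge C_{m,m_0}(1+B)^{b}, \tag{1.2}
$$
with explicit exponents $a>8m+7\ge31$ and $b>7m+7\ge28$. At best, this becomes effective at time about $(1+B)^{62}$. They leave open the long-time behavior of general $L^1$ solutions, the improvement of their bounds, and the relaxation time of a concentrated vortex.

Liu, Masmoudi and Zhao [LMZ] prove an analogue of (1.2) on the half plane. A remark in their introduction also states, without proof, a two-term expansion on $\mathbb R^2$ with remainder $O_{L^1}(t^{-1})$. For the inviscid problem, including dispersion of positive vorticity, see Guo and Luo [GL].

### New results

**Theorem 1 (decay).** There is a universal $c_0>0$ such that, for all $\omega_0\in L^1$, $t>0$ and $1\le q\le\infty$,
$$
\|\omega(t)\|_q\le CA\,\Lambda(t)^{1-1/q},\qquad \Lambda(t)=\frac1t\Big(\frac1{1+t}+e^{-c_0t/R}\Big).
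$$

Set $T_*=C_*R\log R$, where $C_*$ is a sufficiently large universal constant. Then $\Lambda(t)\le Ct^{-2}$ for $t\ge T_*$, which is the decay rate of $G_t$.

**Theorem 2 (all integrable data).** Let $\omega_0\in L^1$.

(a) For $T\ge T_*$ and $t\ge2T$,
$$\|\omega(t)-S(t-T)\omega(T)\|_1\le \frac{CA^2}{\sqrt{Tt}}.$$

(b) For every $1\le q\le\infty$, $\ t^{2(1-1/q)}\|\omega(t)-MG_t\|_q\to0$ as $t\to\infty$.

By starting at a time $\varepsilon\downarrow0$, both theorems extend to any mild solution on $(0,\infty)$ with $\sup_t\|\omega(t)\|_1\le A$. This includes such solutions issued from finite measures.

**Theorem 3 (rates).**

(a) Let $m\ge1$ and $\int|z|^m|\omega_0|\le Ad^m$. For $t\ge R^3+d^2$ and $1\le q\le\infty$,
$$
t^{2(1-1/q)}\|w_t^m(\omega(t)-MG_t)\|_q\le C_mA\Big(\frac{R^3+d^2}{t}\Big)^{1/2}.
$$
In particular, **(1.2) holds with $a=3/2$ and $b=3$, for all $m\ge1$ and $m_0>m+1$.**

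(b) If $\omega_0$ has one sign, $A=|M|$ and $\int|z|^2|\omega_0|\le Ad^2$, then for all $t>0$,
$$
\|\omega(t)-MG_t\|_1\le CA\Big(\frac{R\log R+d^2}{t}\Big)^{1/2}.
$$

**Theorem 4 (sharpness).** Let $\omega_0=-A(\pi\lambda^2)^{-1}e^{-|z|^2/\lambda^2}$ with $A\ge1$ and $0<\lambda\le1$. For $t\ge2$ and $1<q\le\infty$,
$$
\|\omega(t)\|_q\ge c_qA\Big[\frac1t\Big(\frac1t+e^{-4\pi t/A}\Big)\Big]^{1-1/q}, \tag{1.3}
$$
$$
\|\omega(t)-MG_t\|_1\ge2A\Big[1-\Big(\frac{4\pi t/A+C}{\log t}\Big)^{1/2}\Big]. \tag{1.4}
$$
Inequality (1.4) also holds with $MG_t$ replaced by $S(t-T)\omega(T)$, for any $0\le T\le t/2$.

Thus Theorem 1 is optimal for all $t\ge2$, up to the values of the constants. At time $t=\frac{\kappa}{4\pi}A\log A$ with $0<\kappa<1$, the right side of (1.4) is $2A(1-\sqrt\kappa-o(1))$ as $A\to\infty$. So the scale $R\log R$ in Theorems 2(a) and 3(b) is optimal too. I do not claim that the scale $R^3$ in Theorem 3(a) is optimal.

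**Theorem 5 (a nonlinear logarithmic term).** Suppose $\int(1+|z|^4)|\omega_0|<\infty$. Put $\beta=\int y\,\omega_0$ and $\Gamma_t=\partial_y+t\partial_x$. As $t\to\infty$,
$$
\omega(t)=MG_t-\beta\,\Gamma_tG_t+\frac{3M^2}{8\pi}(\log t)\,\Gamma_t^2G_t+O_{L^1}(t^{-1}),
$$
where the implied constant depends on $\omega_0$.

The quantity $t\|\Gamma_t^2G_t\|_1$ has a positive limit. Hence, when $M\neq0$, the remainder in the two-term expansion has exact order $t^{-1}\log t$. This corrects the remark in [LMZ] mentioned above; their half-plane theorems are not affected.

**Method.** The shear moves any two particles past each other in a definite direction. We measure this with a bounded two-particle functional, in the spirit of Bony's functional [B] and of interaction Morawetz estimates [CKSTT, Mo]. The key point is that the positive term in its derivative also controls the Biot–Savart nonlinearity, with no logarithmic loss. The lower bounds come from the classical Hamiltonian of the inviscid flow.

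## 2. Preliminaries

### The linear flow

Let $E_t(x,y)=(x+ty,y)$. Then
$$
S(t)\varphi(z)=\int G_t(z-E_tz')\varphi(z')\,dz',
$$
where $G_t$ is the centered Gaussian density with covariance
$$
\Sigma_t=\begin{pmatrix}2t+2t^3/3&t^2\\ t^2&2t\end{pmatrix},\qquad \det\Sigma_t=4t^2(1+t^2/12).
$$
Integration by parts gives
$$
S(t)\operatorname{div}F(z)=\int\big[(\partial_xG_t)(z-E_tz')F_1(z')+(\Gamma_tG_t)(z-E_tz')F_2(z')\big]dz'. \tag{2.1}
$$
Let $\tilde S$ and $\tilde G_t$ be the semigroup and kernel of $2\Delta-y\partial_x$, so that $\tilde G_t$ has covariance $2\Sigma_t$. The explicit formulas give $G_t\le2\tilde G_t$ and $(1+t)|\partial_xG_t|+|\partial_yG_t|\le Ct^{-1/2}\tilde G_t$. Hence, pointwise,
$$
|S(t)\varphi|\le2\tilde S(t)|\varphi|,\qquad |\nabla S(t)\varphi|\le \frac C{\sqrt t}\tilde S(t)|\varphi|,\qquad |S(t)\operatorname{div}F|\le \frac C{\sqrt t}\tilde S(t)|F|. \tag{2.2}
$$
For $t\ge1$ and $0\le\tau\le t$ we have $|E_\tau z|_t\le2|z|_t$. If also $\tau\ge t/2$, then $\|\partial_x^i\partial_y^jG_\tau\|_1\le C_{ij}t^{-(3i+j)/2}$. It follows that, for such $\tau$,
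$$
\|S(\tau)\varphi\|_1\le C\int\min(1,|z|_t)\,|\varphi|\qquad\text{whenever }\int\varphi=0. \tag{2.3}
$$
Mild solutions satisfy Duhamel's formula
$$
\omega(t)=S(t-T)\omega(T)-\int_T^tS(t-s)\operatorname{div}(u\omega)(s)\,ds. \tag{2.4}
$$

### Reduction to smooth data

We use the elementary bound
$$
\big\||K|*|\varphi|\big\|_\infty\le C\|\varphi\|_1^{1/2}\|\varphi\|_\infty^{1/2}. \tag{2.5}
$$
The map $\omega_0\mapsto\omega(t)$ is continuous in $L^1$. For short times this comes from the contraction argument of [LZZ, §2], which is uniform on compact subsets of $L^1$. For later times it follows from (2.4) and Gronwall's lemma, since (2.5) gives $\|u\omega-u'\omega'\|_1\le CAt^{-1/2}\|\omega-\omega'\|_1$ for two solutions.

By approximation and Fatou's lemma, it therefore suffices to prove Theorems 1, 2(a) and 3 for nonzero Schwartz data. The solution is then smooth and rapidly decaying, and $u$ is bounded with all its derivatives, locally uniformly in time. This justifies the integrations by parts below. Theorems 2(b) and 5 will be deduced directly for mild solutions.

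### A positive majorant

Put $v=(y,0)+u$. A nonnegative solution of $\partial_t\theta+v\cdot\nabla\theta=\Delta\theta$ conserves its mass and satisfies
$$
\frac d{dt}\|\theta\|_2^2=-2\|\nabla\theta\|_2^2,\qquad \|\theta(t)\|_2^2\le\frac{\|\theta(0)\|_1^2}{8\pi t},\qquad \|\theta(t)\|_\infty\le\frac{\|\theta(0)\|_1}{4\pi t}. \tag{2.6}
$$
The last two inequalities are the sharp bounds of Carlen and Loss [CL]. They are proved by differentiating $\|\theta(s)\|_{q(s)}$ and applying the logarithmic Sobolev inequality. A divergence-free drift drops out of this computation, so the linear growth of $v$ is harmless.

Let $f$ be the solution of this linear equation with $f(0)=|\omega_0|$. By the maximum principle, (2.5) and (2.6),
$$
|\omega|\le f,\qquad \|f\|_1\le A,\qquad \|u(t)\|_\infty\le CAt^{-1/2}. \tag{2.7}
$$

## 3. The interaction estimate

**Proposition 6.** There is a universal $C_0\ge1$ with the following property. Let $I\subset[R,\infty)$ be a compact interval and let $\ell\ge\sqrt{C_0R}$. Suppose that $h,J,k$ are smooth and rapidly decaying on $I\times\mathbb R^2$, and that
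$$
\partial_th+y\partial_xh+\operatorname{div}J=\Delta k,
$$
$$
|\omega|\le h,\qquad |J|\le|u|h,\qquad |k|\le2h,\qquad \|h\|_1\le2A.
$$
Then
$$
\int_I\big(\ell^2\|h\|_2^2+\ell\|uh\|_1\big)dt\le CA^2\Big(1+\frac{|I|}{\ell^2}\Big)+C\ell^4\int_I\|\nabla h\|_2^2\,dt. \tag{3.1}
$$

No sign is imposed on $k$. This will allow $h$ to contain a solution of the backward equation.

*Proof.* Define
$$
\langle F\rangle=\iint F(z-z')h(z)h(z')\,dz\,dz'=\int F(z)\,\mathcal C(z)\,dz,\qquad \mathcal C(z)=\int h(z'+z)h(z')\,dz' .
$$
We have $h\ge0$ and $\mathcal C(z)=\|h\|_2^2-\frac12\|h(\cdot+z)-h\|_2^2$. Therefore
$$
0\le\mathcal C(z)\le\|h\|_2^2,\qquad \mathcal C(z)\ge\|h\|_2^2-\tfrac12|z|^2\|\nabla h\|_2^2. \tag{3.2}
$$
Let $P_\ell(x)=\frac{\ell}{\pi(x^2+\ell^2)}$ be the Poisson kernel, and set
$$
Q=\Big\langle \frac{P_\ell(x)\,y^2}{\sqrt{y^2+\ell^2}}\Big\rangle,\qquad \mathcal E=\Big\langle P_\ell(x)\sqrt{y^2+\ell^2}\Big\rangle+\ell^2\|h\|_2^2 .
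$$
Note that $\langle P_\ell\rangle\le\mathcal E/\ell$.

**Step 1: coercivity.** The set $\{|x|\le\ell,\ \ell\le|y|\le2\ell\}$ has area $4\ell^2$. On it, the weight defining $Q$ is bounded below by a positive universal constant. By (3.2),
$$\ell^2\|h\|_2^2\le C\big(Q+\ell^4\|\nabla h\|_2^2\big).$$
In the first term of $\mathcal E$, the region $|y|\ge\ell$ contributes at most $2Q$, and the region $|y|\le\ell$ contributes at most $2\sqrt2\,\ell^2\|h\|_2^2$. Thus
$$
\mathcal E\le C\big(Q+\ell^4\|\nabla h\|_2^2\big). \tag{3.3}
$$

**Step 2: the velocity.** We claim that
$$
\|uh\|_1\le C\mathcal E/\ell. \tag{3.4}
$$
Let $H$ be the Hilbert transform in $x$, so that $HP_\ell=\frac{x}{\pi(x^2+\ell^2)}$. Decompose
$$
K=\big(0,\tfrac12HP_\ell(x)\big)+K',\qquad K'=\frac1{2\pi}\Big(-\frac y{|z|^2},\ \frac{x(\ell^2-y^2)}{|z|^2(x^2+\ell^2)}\Big).
$$
For $|y|\ge\ell$, the inequalities $|z|^2\ge x^2+\ell^2$ and $|xy|\le|z|^2/2$ give $|K'|\le|y|P_\ell(x)/\ell$. On the remaining strip, integrate the first component in $x$ first, and the second in $y$ first. This gives
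$$
\int_{|y|\le\ell}|K'|\le\frac1{2\pi}(2\pi\ell+\pi^2\ell)\le3\ell .
$$
Since $|\omega|\le h$, (3.2) yields $\|(K'*\omega)h\|_1\le\langle|K'|\rangle\le3\mathcal E/\ell$.

For the other part of $K$, let $\bar h=\int h\,dy$ and $\bar\omega=\int\omega\,dy$, so that $|\bar\omega|\le\bar h$. We use $P_\ell=P_{\ell/2}*P_{\ell/2}$ and the fact that $H$ is an isometry of $L^2(\mathbb R)$:
$$
\int|HP_\ell*\bar\omega|\,\bar h\,dx\le\int|H(P_{\ell/2}*\bar\omega)|\,(P_{\ell/2}*\bar h)\,dx\le\|P_{\ell/2}*\bar h\|_2^2=\langle P_\ell\rangle .
$$
This proves (3.4).

**Step 3: the functional.** Let
$$
\phi(x,y)=\frac1\pi\arctan\Big(\frac x\ell\Big)\frac{y}{\sqrt{y^2+\ell^2}} .
$$
Then $\phi(-z)=\phi(z)$, $\ \langle y\partial_x\phi\rangle=Q$, and
$$
|\phi|\le\tfrac12,\qquad|\partial_x\phi|\le P_\ell,\qquad|\partial_y\phi|\le\ell^{-1},\qquad|\Delta\phi|\le\ell^{-1}P_\ell+\ell^{-2}.
$$
The equation for $h$ gives
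$$
\frac d{dt}\langle\phi\rangle=Q+2\iint\big[\nabla\phi(z-z')\cdot J(z)+\Delta\phi(z-z')\,k(z)\big]h(z')\,dz\,dz'.
$$
By (2.7), $\|u\|_\infty\le C\sqrt R$ on $I$. Together with (3.4), this gives
$$
\begin{aligned}
\frac d{dt}\langle\phi\rangle&\ge Q-C(\sqrt R+\ell^{-1})\langle P_\ell\rangle-\frac{CA}\ell\|uh\|_1-\frac{CA^2}{\ell^2}\\
&\ge Q-C\Big(\frac{\sqrt R}\ell+\frac R{\ell^2}\Big)\mathcal E-\frac{CA^2}{\ell^2}.
\end{aligned}
$$
If $C_0$ is large enough, (3.3) now yields
$$
\frac d{dt}\langle\phi\rangle\ge c\,\mathcal E-\ell^4\|\nabla h\|_2^2-CA^2\ell^{-2}.
$$
Integrate over $I$, and use $|\langle\phi\rangle|\le2A^2$ and (3.4). ∎

## 4. Proof of Theorem 1

We prove the stronger bound
$$
\|f(t)\|_\infty\le CA\Lambda(t). \tag{4.1}
$$
The theorem follows by interpolation with $L^1$. For $t\le2R$, (4.1) follows from (2.6), so fix $t>2R$.

We use duality, as in Nash's argument [N]. Let $g$ solve the backward equation $\partial_sg+v\cdot\nabla g=-\Delta g$ on $[t/2,t]$, with arbitrary final data $0\le g(t)\in C_c^\infty$ of mass $A$. Define
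$$
n(s)=A^{-2}\big(\|f(t/2+s)\|_2^2+\|g(t-s)\|_2^2\big),\qquad0<s\le t/4 .
$$
By (2.6), applied also with time reversed, $n$ is nonincreasing and $n(s)\le1/s$. The integral $\int fg$ is constant in time. Evaluating it at time $3t/4$ gives $\int f(t)g(t)\le A^2n(t/4)$. It therefore suffices to prove $n(t/4)\le C\Lambda(t)$.

**A recursion.** We claim that there is a universal $C_1\ge1$ such that
$$
n(s+\tau)\le\tfrac18n(s)+C_1\tau^{-2}\qquad\text{if }\ \tau\ge\tau_0:=C_1R\ \text{ and }\ s+\tau\le t/4. \tag{4.2}
$$
Let $L\ge1$, to be fixed below, and put $\ell^2=\tau/L$. For $\tau\ge LC_0R$ we apply Proposition 6 twice, with $J=uh$:

- on $[t/2+s,\ t/2+s+\tau]$, with $h=k=f$;
- on $[t-s-\tau,\ t-s]$, with $h=f+g$ and $k=f-g$.

On the first interval, $\|h\|_2\ge\|f(t/2+s+\tau)\|_2$. On the second, $\|h\|_2\ge\|g(t-s-\tau)\|_2$. On each of them, the energy identity in (2.6) gives $\int\|\nabla h\|_2^2\le A^2n(s)$. Adding the two estimates, we obtain
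$$
L\ell^4\,n(s+\tau)\le C(1+L)+C\ell^4n(s).
$$
Choosing $L\ge8C$, and then $C_1$ large, proves (4.2).

**Iteration.** All arguments of $n$ below are understood to be at most $t/4$. Steps of length $\tau_0$ give
$$
n(j\tau_0)\le8^{1-j}\tau_0^{-1}+2C_1\tau_0^{-2},\qquad j\ge1 .
$$
Let $j_0$ be the least integer with $8^{1-j_0}\le\tau_0^{-1}$. For $1\le j\le j_0$, the right side is at most $C8^{-j}\tau_0^{-1}$. If $\tau_0\le s\le4j_0\tau_0$, take $j=\min(\lfloor s/\tau_0\rfloor,j_0)\ge s/(4\tau_0)$ to obtain
$$
n(s)\le Cs^{-1}e^{-cs/R}.
$$
This bound also holds for $s\le\tau_0$, because $n(s)\le1/s$.

Next put $s_i=(j_0+2^i-1)\tau_0$ for $i\ge0$. Induction using (4.2) with $\tau=2^i\tau_0$ gives
$$
n(s_i)\le8C_1(2^i\tau_0)^{-2}.
$$
If $s\ge4j_0\tau_0$, the largest $i$ with $s_i\le s$ satisfies $2^{i+1}\tau_0\ge3s/4$. Hence $n(s)\le Cs^{-2}$ in this range. Taking $s=t/4$ proves (4.1). ∎

## 5. Proof of Theorem 2

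Fix $C_*\ge2C_0+2/c_0$. For $\tau\ge T_*$ we then have $\tau\ge C_0R$, $\ \Lambda(\tau)\le C\tau^{-2}$ and $\|f(\tau)\|_2^2\le CA^2\tau^{-2}$. Proposition 6 with $h=f$, $I=[\tau,2\tau]$ and $\ell^2=\tau$ gives $\int_\tau^{2\tau}\|uf\|_1\le CA^2\tau^{-1/2}$. Summing over dyadic intervals,
$$
\int_T^\infty\|uf\|_1\,ds\le CA^2T^{-1/2}\qquad(T\ge T_*). \tag{5.1}
$$

**(a)** Let $\omega_L(s)=S(s-T)\omega(T)$ and $r=\omega-\omega_L$, and put $I=[3t/4,t]$. By (2.4), (2.2) and Fubini's theorem,
$$
\int_I\|r(s)\|_1\,ds\le C\sqrt t\int_T^t\|uf\|_1\,ds .
$$
So some $s_0\in I$ satisfies $\|r(s_0)\|_1\le CA^2/\sqrt{Tt}$.

To pass from $s_0$ to $t$, use the equation $\partial_sr+v\cdot\nabla r-\Delta r=-u\cdot\nabla\omega_L$. The $L^1$ contraction property and (2.2) give
$$
\|r(t)\|_1\le\|r(s_0)\|_1+Ct^{-1/2}\int_I\|ug\|_1\,ds,\qquad g(s):=\tilde S(s-T)|\omega(T)| .
$$
Here we used that $s-T\ge t/4$ on $I$. For the same reason, $\|g(3t/4)\|_2^2\le CA^2t^{-2}$.

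Apply Proposition 6 on $I$ with $h=f+g$, $J=uf$, $k=f+2g$ and $\ell^2=t$. The energy identities for $f$ and $g$ give $\int_I\|\nabla h\|_2^2\le CA^2t^{-2}$. Hence $\int_I\|ug\|_1\le CA^2t^{-1/2}$, and (a) follows.

**(b)** Take $T=T_*$. The function $\varphi=\omega(T)-MG_T$ has mean zero, and $S(t-T)G_T=G_t$. By (2.3) and dominated convergence, $\|S(t-T)\varphi\|_1\to0$. Together with (a), this proves the case $q=1$.

For $s\ge T_*$, Theorem 1 and (2.5) give $\|u\omega(s)\|_\infty\le CA^2s^{-3}$. Duhamel's formula on $[t/2,t]$ therefore yields
$$
t^2\|\omega(t)-MG_t\|_\infty\le C\|\omega(t/2)-MG_{t/2}\|_1+CA^2t^{-1/2}\longrightarrow0 .
$$
The other values of $q$ follow by interpolation. ∎

## 6. Proof of Theorem 3(a)

In this section constants may depend on $m$. Put $D=R^3+d^2$, fix $t\ge D$, and write $w=w_t$. By interpolation it suffices to estimate the norm
$$
\|\varphi\|_*=\|w^m\varphi\|_1+t^2\|w^m\varphi\|_\infty .
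$$
For $0<\tau\le t$ we have $w(z)\le2w(z-E_\tau z')w(z')$ and $\|w^m\tilde G_\tau\|_1\le C$. If also $\tau\ge t/4$, then $\|\tilde G_\tau\|_*\le C$. Hence
$$
\|\tilde S(\tau)\varphi\|_*\le C\|\varphi\|_*\quad(0<\tau\le t),\qquad \|\tilde S(\tau)\varphi\|_*\le C\|w^m\varphi\|_1\quad(t/4\le\tau\le t). \tag{6.1}
$$

**Velocity.** By Theorem 1 and (2.5), $\|u(s)\|_\infty\le CR\Lambda(s)^{1/2}$. Consequently,
$$
\|u(s)\|_\infty\le \frac{CR}s\quad(s\ge R^3/4),\qquad \int_0^s\|u\|_\infty\le C\big(R^{3/2}+\sqrt s\big)\quad(s\ge0). \tag{6.2}
$$
For the second bound we used $R\log(1+s)\le2R\log R+\sqrt s$. Using (6.2) up to time $T_*$ and (5.1) afterwards, we get
$$
\int_0^\infty\|uf\|_1\,ds\le CAR^{3/2}. \tag{6.3}
$$

**Moments.** The function $f(s)/\|\omega_0\|_1$ is the density of the diffusion $Z_s$ with generator $\Delta+v\cdot\nabla$. By variation of constants,
$$
Z_s=E_sZ_0+\int_0^sE_{s-s'}u(s',Z_{s'})\,ds'+\Xi_s,
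$$
where $\Xi_s$ has density $G_s$. We have $|E_\tau z|_t\le2|z|/\sqrt t$ for $0\le\tau\le t$. Minkowski's inequality and (6.2) therefore give
$$
\int|z|_t^m f(s)\le CA\Big(\frac{D+s}t\Big)^{m/2},\qquad0\le s\le t. \tag{6.4}
$$
Combining (6.2)–(6.4), and splitting the last integral below at $s=D$, we obtain
$$
\int_0^t\|w^muf\|_1\,ds\le CAR^{3/2}+CA\int_0^t\|u(s)\|_\infty\Big(\frac{D+s}t\Big)^{m/2}ds\le CA\sqrt D. \tag{6.5}
$$

**A pointwise bound.** On $[t/4,t]$ we have $\|u\|_\infty\le CR/t\le Ct^{-1/2}$. For $s$ in this interval, (2.2) and (2.4) give
$$
|\omega(s)|\le2\tilde S(s-t/4)|\omega(t/4)|+Ct^{-1/2}\int_{t/4}^s(s-s')^{-1/2}\tilde S(s-s')|\omega(s')|\,ds' .
$$
Iterate this inequality, using the positivity and the semigroup property of $\tilde S$. The $j$-th term is at most $C^j/(j/2)!$ times the first term. The remainder tends to zero because $\omega$ is bounded. Thus $|\omega(s)|\le C\tilde S(s-t/4)|\omega(t/4)|$. By (6.1) and (6.4),
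$$
\|\omega(s)\|_*\le CA,\qquad t/2\le s\le t. \tag{6.6}
$$

**Conclusion.** Use (2.4) with $T=0$, and split the integral at $t/2$. By (2.2), (6.1), (6.5) and (6.6),
$$
\|\omega(t)-S(t)\omega_0\|_*\le \frac C{\sqrt t}\int_0^{t/2}\|w^muf\|_1\,ds+\frac{CRA}t\int_{t/2}^t\frac{ds}{\sqrt{t-s}}\le CA\sqrt{D/t}.
$$
Moreover, $\|G_t(\cdot-\zeta)-G_t\|_*\le C(|\zeta|_t+|\zeta|_t^m)$. This follows from the mean value theorem if $|\zeta|_t\le1$, and from the triangle inequality otherwise. Take $\zeta=E_tz'$ and integrate against $|\omega_0(z')|$. Since $d\le\sqrt t$, this gives $\|S(t)\omega_0-MG_t\|_*\le CAd/\sqrt t$, and the estimate is proved.

Finally, let $m_0>m+1$. The Cauchy–Schwarz inequality gives $\int(1+|z|^m)|\omega(1)|\le C_{m,m_0}B$. Apply the estimate from initial time $1$, with $A=C_{m,m_0}B$, $d=1$ and $q=2$. Since $\|G_t-G_{t-1}\|_*\le C/t$, we obtain (1.2) with $a=3/2$ and $b=3$. ∎

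## 7. Vorticity of one sign

Write $\omega=Mp$, where $p(t)$ is a probability density and $|M|=A$. Define
$$
\xi^2=\int x^2p,\qquad\sigma^2=\int y^2p,\qquad W=\iint\log|z-z'|\,p(z)p(z')\,dz\,dz' .
$$
Symmetrizing the Biot–Savart integral gives
$$
\int yu_2\,p=-\int xu_1\,p=\frac M{4\pi}\iint\frac{(x-x')(y-y')}{|z-z'|^2}\,p(z)p(z')\,dz\,dz' .
$$
This is at most $A/(8\pi)$ in absolute value. Hence $(\sigma^2)'\le R$ and $(\xi^2)'\le2\xi\sigma+R$. If $\int|z|^2p(0)\le d^2$, it follows that
$$
\sigma(t)^2\le d^2+Rt,\qquad\xi(t)\le\sqrt{d^2+Rt}+\int_0^t\sigma . \tag{7.1}
$$

The variational derivative of $\frac12\sigma^2-\frac M{4\pi}W$ with respect to $p$ is $\Psi=\frac12y^2-\frac1{2\pi}\log|\cdot|*\omega$. It satisfies $v\cdot\nabla\Psi=0$ and $\Delta\Psi=1-Mp$. This gives the energy identity
$$
\frac d{dt}\Big(\frac{\sigma^2}2-\frac M{4\pi}W\Big)=1-M\|p\|_2^2. \tag{7.2}
$$

We also use the following fact, where $\log_\pm=\max(\pm\log,0)$. If a random variable $\zeta\ge0$ satisfies $\mathbb P(\zeta<\varepsilon)\le C\varepsilon^\delta$ for $0<\varepsilon<1$, then
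$$
\mathbb E\log_-\zeta=\int_0^1\mathbb P(\zeta<\varepsilon)\,\frac{d\varepsilon}\varepsilon\le \frac C\delta. \tag{7.3}
$$
Let $Z=(X,Y)$ and $Z'=(X',Y')$ be independent with density $p(t)$. By (2.6), we may apply (7.3) to $|Z-Z'|/\sqrt t$. Together with Jensen's inequality, this gives
$$
\mathbb E\log_-\frac{|Z-Z'|}{\sqrt t}\le C,\qquad \tfrac12\log t-C\le W\le\tfrac12\log(2\xi^2+2\sigma^2). \tag{7.4}
$$

### Proof of Theorem 3(b)

Let $T=T_*+d^2$. The claim is trivial for $t\le2T$, so assume $t>2T$.

By (7.1) and (7.4), $|W|\le C\log T$ on $[1,T]$. By (2.6), $\int_1^T\|p\|_2^2\le\log T$. Integrating (7.2) from time $1$ gives
$$
\sigma(s)^2\le d^2+R+2T+CR\log T\le CT\qquad(1\le s\le T),
$$
where we used $R\log T\le R\log R+T$. By (7.1), the same bound holds for $s\le1$, and $\xi(T)\le CT^{3/2}$. Hence
$$
\int|z|_t\,|\omega(T)-MG_T|\le CA\sqrt{T/t}.
$$
Now apply (2.3) and Theorem 2(a), noting that $A^2/\sqrt{Tt}\le A\sqrt{T/t}$. ∎

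### Proof of Theorem 4

Here $M=-A$, $\ \sigma(0)^2\le1$, $\ W(0)\le\log\lambda+C$ and $\|p(0)\|_2^2\le\lambda^{-2}$. Use the monotonicity of $\|p\|_2$ on $[0,\lambda^2]$, and the decay bound in (2.6) afterwards. For $t\ge1$ this gives
$$
\int_0^t\|p\|_2^2\le1+\frac1{8\pi}\log\frac t{\lambda^2}.
$$
Integrate (7.2) and multiply by $4\pi/A$. The terms containing $\log\lambda$ cancel, and we obtain
$$
\frac{2\pi\sigma^2}A+W\le\frac{4\pi t}A+\frac12\log t+C\qquad(t\ge1). \tag{7.5}
$$

*Proof of (1.3).* Let $q'$ be the conjugate exponent of $q$, and put $N=\|p(t)\|_q^{q'}$. We must show that $N\ge c_qt^{-1}(t^{-1}+e^{-4\pi t/A})$.

By Hölder's inequality, $\mathbb P(Z\in O)\le(N|O|)^{1/q'}$ for every measurable set $O$. In particular, (7.3) applies to $\sqrt N|Z-Z'|$. Separating the event $|Y|>\sigma\varepsilon^{-1/2}$, we also get
$$
\mathbb P\big(\sigma N|X-X'|<\varepsilon\big)\le\varepsilon+(4\sqrt\varepsilon)^{1/q'} .
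$$
Hence (7.3) gives the two bounds
$$
W\ge-\tfrac12\log N-C_q,\qquad W\ge-\log(\sigma N)-C_q. \tag{7.6}
$$
If $t\le A$, the first bound and (7.5) give $N\ge c_q/t$, which suffices.

Now let $t\ge A$. Combine (7.5) with the second bound and the inequality $\log\sigma-2\pi\sigma^2/A\le\frac12\log A$. This gives
$$
N\ge c_q(At)^{-1/2}e^{-4\pi t/A}\ge c_qt^{-1}e^{-4\pi t/A}.
$$
Moreover, (7.1), (7.4) and (7.5) give $\sigma(s)^2\le2s+CA$ for all $s\ge0$. Thus $\sigma(t)\le Ct^{1/2}$ and $\xi(t)\le Ct^{3/2}$. By Chebyshev's inequality, half of the mass of $p(t)$ lies in a rectangle of area $Ct^2$. So $N\ge c_qt^{-2}$ as well, and (1.3) follows.

*Proof of (1.4).* Let $g$ be either $G_t$ or $S(t-T)p(T)$ with $T\le t/2$. It is a probability density whose $x$-marginal is bounded by $Ct^{-3/2}$. By (7.3),
$$\iint\log_-\frac{|x-x'|}{t^{3/2}}\,g(z)g(z')\,dz\,dz'\le C.$$
Put $\mu=\min(p(t),g)$ and $\alpha=\int\mu$. Using first $\mu\le g$, then $\mu\le p(t)$, and finally (7.4) and (7.5), we find
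$$
\alpha^2\log t-C\le\iint\log\frac{|x-x'|}{\sqrt t}\,\mu(z)\mu(z')\,dz\,dz'\le\mathbb E\log_+\frac{|Z-Z'|}{\sqrt t}\le\frac{4\pi t}A+C .
$$
Since $\|\omega(t)-Mg\|_1=2A(1-\alpha)$, this proves (1.4). ∎

## 8. Proof of Theorem 5

In this section constants may depend on $\omega_0$. Put $F=u\omega$. Since $K$ is odd, $\int F=0$. By (2.4) and the moment bound (6.4), it follows that $\int y\,\omega(s)=\beta$ for all $s$.

**Step 1: the nonlinear flux.** Write $\omega(s,z)=s^{-2}\Theta_s(X,Y)$, where now $X=s^{-3/2}x$ and $Y=s^{-1/2}y$. Let $\gamma$ be the centered Gaussian density with covariance $\left(\begin{smallmatrix}2/3&1\\1&2\end{smallmatrix}\right)$. In these variables the covariance of $G_s$ differs from that of $\gamma$ by $O(s^{-2})$. So Theorem 3(a), with $m=4$ and $q=\infty$, provides a time $T\ge1$ such that
$$
|\Theta_s-M\gamma|\le Cs^{-1/2}(1+|X|+|Y|)^{-4}\qquad(s\ge T). \tag{8.1}
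$$
We have $K(x,y)=\frac12\big(-\operatorname{sgn}(y)P_{|y|}(x),\,HP_{|y|}(x)\big)$. Therefore $u=s^{-3/2}U_s[\Theta_s]$, where
$$
U_s[\Theta](\cdot,Y)=\frac12\int\big(-\operatorname{sgn}(Y-Y'),\,H\big)\big(P_{|Y-Y'|/s}*\Theta(\cdot,Y')\big)\,dY' .
$$
By Minkowski's inequality, $\|U_s[\Theta]\|_{L^\infty_YL^2_X}\le\|\Theta\|_{L^1_YL^2_X}$. Hence
$$
\|U_s[\Theta]\,\Theta'\|_1\le\|\Theta\|_{L^1_YL^2_X}\|\Theta'\|_{L^1_YL^2_X}. \tag{8.2}
$$
The function $(1+|X|+|Y|)^{-2}$ belongs to $L^1_YL^2_X$. So (8.1) and (8.2) give, for $s\ge T$,
$$
\|w_s^2F(s)\|_1\le Cs^{-3/2},\qquad \int yF_2(s)=\frac{M^2}s\int Y\gamma\,U_s[\gamma]_2+O(s^{-3/2}). \tag{8.3}
$$
Let $\rho=\int\gamma\,dY$. The inequality $\|P_\delta*\varphi-\varphi\|_2\le\delta\|\varphi'\|_2$ shows that
$$\big\|U_s[\gamma]_2(\cdot,Y)-\tfrac12H\rho\big\|_{L^2_X}\le C(1+|Y|)/s.$$
The covariance of $\gamma$ gives $\int Y\gamma\,dY=\frac32X\rho$. Symmetrization gives $\int X\rho\,H\rho\,dX=\frac1{2\pi}$. Therefore
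$$
\int yF_2(s)=\frac{3M^2}{8\pi s}+O(s^{-3/2}). \tag{8.4}
$$

**Step 2: expansion of Duhamel's formula.** Let $t\ge2T$ and $t/2\le\tau\le t$. For $0\le j\le2$, the explicit form of the kernel gives
$$
\|\Gamma_\tau^jG_\tau\|_1\le Ct^{-j/2},\qquad\|\Gamma_\tau^jG_\tau-\Gamma_t^jG_t\|_1\le C(t-\tau)\,t^{-1-j/2}. \tag{8.5}
$$
For $j=0,1$, Taylor's formula gives
$$
\big\|(\Gamma_\tau^jG_\tau)(\cdot-E_\tau z')-\Gamma_\tau^jG_\tau+y'\,\Gamma_\tau^{j+1}G_\tau\big\|_1\le Ct^{-j/2}\big(t^{-3/2}|x'|+|z'|_t^2\big). \tag{8.6}
$$
Integrate (8.6) with $j=0$ and $\tau=t-T$ against $\omega(T)-MG_T$. This function has mean zero, $y$-moment $\beta$ and finite second moments. With (8.5), we obtain
$$
S(t-T)\omega(T)=MG_t-\beta\,\Gamma_tG_t+O_{L^1}(t^{-1}).
$$

It remains to expand the integral in (2.4). By (2.2) and (8.3), the times $s\in[t/2,t]$ contribute $O_{L^1}(t^{-1})$.

For $T\le s\le t/2$, use (2.1) with $\tau=t-s$. The $F_1$ term is $O_{L^1}(t^{-3/2}s^{-3/2})$. For the $F_2$ term, use (8.6) with $j=1$, the cancellation $\int F_2=0$, and the inequality
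$$t^{-3/2}|x'|+|z'|_t^2\le (s/t)\,w_s(z')^2.$$
Together with (8.3) and (8.5), these give
$$
-S(t-s)\operatorname{div}F(s)=\Big(\int yF_2(s)\Big)\Gamma_t^2G_t+O_{L^1}\big(t^{-3/2}s^{-1/2}\big).
$$
Integrate over $[T,t/2]$ and insert (8.4). The result is $\frac{3M^2}{8\pi}(\log t)\,\Gamma_t^2G_t+O_{L^1}(t^{-1})$, which proves the theorem. ∎
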